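# Multi-Commodity Flow in Polylogarithmic Depth: Vertex Capacities versus Directions

Claude

*Autonomous unpublished manuscript*

## Abstract

We give a $(1+\epsilon)$-approximation algorithm for minimum-cost multi-commodity flow in undirected graphs with capacities and costs on vertices and edges. It has $\mathrm{poly}(\log n,1/\epsilon)$ depth and polynomial work, so the problem has an RNC approximation scheme. The best previous depth was $n^{o(1)}$, obtained through length-constrained flow shortcuts. Our algorithm reduces the problem to polylogarithmically many parallel rounds of single-commodity flow. Its main tool is a random tree, built around a known flow, that substitutes for oblivious routing, which is known to fail under vertex capacities.

Length-constrained expander decomposition also exists in directed graphs with symmetric demands. We show that our algorithm cannot follow it there. Approximating the congestion of a symmetric demand within any constant, or even within $(\log n)^{1/4}$, in polylogarithmic depth would give polylogarithmic depth and quasi-polynomial work for every problem in P.

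## 1 Introduction

Multi-commodity flow is a packing linear program with one variable per path. Explicit packing programs can be approximated in NC [LN93], but here there are exponentially many variables. Parallel algorithms that work with the paths directly need depth polynomial in the number of edges on a flow path [Coh95, AKR12]. Two techniques remove this dependence in undirected graphs.

**Oblivious Routing.** With edge capacities only, a hierarchical decomposition [Räc02, RST14] gives a linear map that routes every demand with polylogarithmic loss in congestion. First-order methods boost this loss to $1+\epsilon$ for any number of commodities [She17], and the decomposition can be built in polylogarithmic depth [AKL+24]. This approach does not handle capacities and costs together. It also breaks down under vertex capacities, where oblivious routing can lose a polynomial factor [HKRL07].

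**Length-Constrained Flow Shortcuts.** A flow shortcut [HHL+24] augments the graph so that flow paths have few edges, while length and congestion are approximately preserved. Haeupler, Long, Saranurak and Wang [HLSW25] extended length-constrained expander decomposition to vertex-capacitated graphs and to directed graphs with symmetric demands, aiming at flow algorithms in both settings. For vertex capacities they obtained shortcuts with $2^{O(1/\delta)}$ steps and congestion slack $n^{O(\delta)}$, for a parameter $\delta$.

Building on this, [HJL+25] solved $k$-commodity minimum-cost flow with vertex capacities to accuracy $1+\epsilon$, with $mk\,n^{o(1)}$ work and $n^{o(1)}$ depth. The depth of such an algorithm pays for both the steps and the congestion slack, and the two bounds of [HLSW25] balance at $2^{\Theta(\sqrt{\log n})}$. This leaves a basic question.

> *Can multi-commodity flow be approximated in polylogarithmic depth in vertex-capacitated graphs, or in directed graphs with symmetric demands?*

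### 1.1 Our Results

The answer differs between the two settings.

**Vertex-Capacitated Graphs.** Commodity $j$ has a demand vector $b_j\in\mathbb Z^V$ with zero sum, so it may have many sources and sinks. The load of a vertex or edge is the total value of the flow paths containing it. All input numbers are integers bounded by $\mathrm{poly}(n)$.

**Theorem 1.1.** *Let $G$ be an undirected graph with positive capacities and nonnegative costs on vertices and edges. Suppose that the demands $b_1,\dots,b_k$ can be routed together with congestion $1$ and cost at most a given $B\ge1$. A randomized algorithm with $\mathrm{poly}(n,1/\epsilon)$ work and $\mathrm{poly}(\log n,1/\epsilon)$ depth computes, with high probability, a flow that routes them with congestion at most $1+\epsilon$ and cost at most $(1+\epsilon)B$.*

Trying $O(\epsilon^{-1}\log n)$ scalings of the demands in parallel gives an approximation scheme for maximum concurrent flow under a budget. The theorem also holds for hypergraphs.

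To our knowledge, polylogarithmic depth was not known with any polynomial amount of work, either for vertex capacities without costs or for edge capacities with costs. Our work bound is a large polynomial, so [HJL+25] remains better in work. Whether near-linear work and polylogarithmic depth can be achieved together remains open.

**Directed Graphs with Symmetric Demands.** A demand $D$ between ordered pairs of vertices is *symmetric* if $D(u,v)=D(v,u)$. We call an algorithm *shallow* if it has polylogarithmic depth and quasi-polynomial work.

**Theorem 1.2.** *Suppose that a shallow algorithm approximates, within a factor $(\log n)^{1/4}$, the minimum congestion of a symmetric demand in an $n$-vertex edge-capacitated directed graph. Then every problem in P has a shallow algorithm, which is randomized if the given one is.*

In the deterministic case, the conclusion puts P in polylogarithmic space. Our reduction has quasi-polynomial size, so it does not exclude depth $n^{o(1)}$.

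Vertex-capacitated graphs are a special case of directed graphs with symmetric demands, and [HLSW25] derive the first expander theory from the second. Our two theorems separate the corresponding flow problems, unless P has shallow algorithms.

### 1.2 Our Techniques

**Warm-up: It Suffices to Improve a Known Flow.** One commodity can be routed exactly in RNC. If we have good routings for two halves of the commodities, their union is about a $2$-approximation for all of them. So we need only a procedure that turns a constant approximation into a $(1+\epsilon)$-approximation, applied along a binary tree.

**The Obstacle from Vertex Capacities.** First-order methods improve a flow by repeatedly examining a residual demand $d$. They need either a cheap routing of $d$ or potentials certifying that $d$ is expensive. With edge capacities, one decomposition provides both for every $d$. With vertex capacities, the hierarchy must be *boundary-linked*, meaning that the boundary of each cluster can be routed into the cluster. As [HLSW25] observe, a small vertex cut can have a huge neighborhood, and there is no hope of linking all of it.

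**Our Approach: Link Only the Known Flow.** Each residual demand comes with a flow $g$ that routes it with constant congestion, although perhaps at excessive cost. We link only the part of the boundary that $g$ uses. This part is small when the vertex cut is small.

The cuts are random level sets of the potentials of single-commodity flow problems. The resulting tree stretches distances by a polylogarithmic factor plus an error of small total capacity. It depends on $g$, but that is harmless, since we build new trees in every iteration.

We use the cut-matching game [KRV09] with the entropy potential of [KKOV07], trimming [SW19], and boundary-linkedness [Räc02, GRST21]. Mixing lengths with cuts goes back to hop-constrained routing [GHZ21], and [HJS26] build length-constrained hierarchies from single-commodity minimum-cost flows. Our boosting follows [She17, Zuz23] and the flow boosting of [HHL+24].

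**Hardness.** We encode the interactive proof of [LFKN92, GKR15] as a directed network. Honest transcripts form a well-spread flow. Every cheating transcript collides somewhere with a true message, and the true messages form a cut of small capacity. Two lifts then let commodities share capacity without borrowing each other's routes. Algebraic proof systems were used for the hardness of general linear programs in [KRR16]. Our second lift is in the spirit of [Hes03, CK06].

## 2 Preliminaries

Sections 3 and 4 concern undirected hypergraphs, and Section 5 concerns directed graphs.

**Hypergraphs.** A hypergraph $(V,E)$ has an integer capacity $c_e\ge1$ and a cost $\ell_e\geq 0$ on each hyperedge $e\subseteq V$, where $|e|\ge2$. An *arc* is a triple $(e,u,v)$ with distinct $u,v\in e$, and a *pair* is an arc without its orientation.

A graph $G$ becomes a hypergraph as follows. The nodes are the vertices $v$ and the incidences $(v,f)$ of a vertex with an edge. A vertex $v$ gives the hyperedge consisting of $v$ and its incidences. An edge gives the hyperedge consisting of its two incidences. A path of $G$ becomes a path that uses the corresponding hyperedges once each. Conversely, a hypergraph flow between original vertices gives a flow in $G$ with no larger loads. It therefore suffices to treat hypergraphs, and we may assume they are connected.

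From now on $n$ is the total number of nodes, arcs and commodities. We assume that $n$ is large and $1/n\le\epsilon\le1/2$. Numbers are *poly-bounded* if they are multiples of $1/M$ and at most $M$, for a common integer $M=n^{O(1)}$.

**Flows.** A flow $f$ assigns nonnegative values to arcs. It *routes* the vector $\operatorname{div}f$, which is outflow minus inflow. Its *load* $f[e]$ is the sum of its values on the arcs of $e$. For a multi-commodity flow, the load is also summed over commodities. Reversing a flow negates its divergence and preserves its loads.

The *congestion* of $f$ is $\max_e f[e]/c_e$. For lengths $y\in\mathbb R_{\ge0}^E$, the *length* of $f$ is $y(f)=\sum_e y_ef[e]$. We write $y_a=y_e$ for an arc or pair $a$ of $e$. The symbol $\preceq$ compares loads hyperedge by hyperedge. A *unit flow from $\mu$ to $\pi$* routes $\mu-\pi$, where $\mu$ and $\pi$ are distributions on nodes.

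For demands $d=(d_j)$ and potentials $x=(x_j)$, put
$$\langle x,d\rangle=\sum_{j,v}x_j(v)d_j(v),\qquad d_j(S)=\sum_{v\in S}d_j(v),\qquad \|d(S)\|=\sum_j|d_j(S)|.$$
For a function $p$ on nodes, let $\operatorname{osc}_e p=\max_{v\in e}p(v)-\min_{v\in e}p(v)$.

**Known Tools.**

**Theorem 2.1** ([KUW86, MVV87]). *A minimum-cost single-commodity flow in a directed graph with polynomially bounded integer capacities, demands and costs can be computed in RNC.*

Shortest paths in the residual graph give optimal potentials in NC, which also verify the answer. An acyclic integral flow of polynomial value can be decomposed into paths in NC: pair incoming with outgoing units at each vertex, and use pointer jumping.

**Theorem 2.2** ([CKR04, FRT04]). *In a metric space with at most $n$ points, choose a uniform radius in $[1/4,1/2]$ and a uniform order of the points. Assign each point to the first point within that radius of it. Every ball of radius $\xi\le1/16$ is split by the resulting partition with probability $O(\xi\log n)$.*

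**Theorem 2.3** (Follow the regularized leader; see [Sha12]). *Let $\mathcal W$ be a closed convex subset of the probability simplex in $\mathbb R^N$, and let $G^1,\dots,G^\tau\in[-1,1]^N$. Put $\eta=\sqrt{\ln N/\tau}$, and let $w^t$ maximize $\eta\langle\sum_{s<t}G^s,w\rangle+\mathrm{Ent}(w)$ over $\mathcal W$, where $\mathrm{Ent}$ is Shannon entropy. Then $\sum_t\langle G^t,w^*-w^t\rangle=O(\sqrt{\tau\log N})$ for every $w^*\in\mathcal W$.*

## 3 Trees Built Around a Known Flow

The main result of this section is our substitute for oblivious routing.

**Theorem 3.1.** *Suppose we are given positive poly-bounded lengths $y$, a parameter $\gamma\in[1/\mathrm{poly}(n),1]$, and a multi-commodity flow $g$ with congestion at most $4$ and $y(g)\le4$. Let $d=\operatorname{div}g$. In RNC we can compute a flow $f$ routing $d$, potentials $x$, and $z\in\mathbb R_{\ge0}^E$ such that, with high probability:*

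1. *$\operatorname{osc}_e x_j\le y_e+z_e$ for all $e$ and $j$;*
2. *$\sum_e c_ez_e\le\gamma$;*
3. *$y(f)\le\alpha\langle x,d\rangle$, where $\alpha=O(\log^5n)$ does not depend on $\gamma$;*
4. *$f$ has congestion $O(\gamma^{-1}\log^8n)$.*

We construct one random tree that satisfies these bounds in expectation, and then average independent trees.

### 3.1 Masses, Links and Flow Calls

For a pair $a$, let $U_a$ be the total flow of $g$ on its two arcs, rounded up to a positive multiple of a sufficiently small $1/\mathrm{poly}(n)$. Let $\partial S$ be the set of pairs with exactly one end in $S$. Then
$$\sum_{a\text{ of }e}U_a\le5c_e,\qquad\sum_aU_ay_a\le5,\qquad\|d(S)\|\le U(\partial S).\tag{1}$$

A *scale* is a power of two $h$ with $h_0\le h\le H$. Here $H$ is the least power of two that is at least $\max(1,n\max_ey_e)$, and $h_0$ is the greatest power of two below $\min_ey_e/n$. There are $L=O(\log n)$ scales.

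The *mass* of a node $v\in S$ at scale $h$ is
$$A_{S,h}(v)=\sum_{a\ni v}\frac{U_ay_a}{h}+\sum_{a\ni v,\ a\in\partial S}U_a.$$
We write $A$ when $S$ and $h$ are clear, and $|A|=A(S)$. All masses are positive and poly-bounded. Fix $D=O(\log n)$ so that $(32/31)^D$ exceeds the ratio between any two possible values of $|A|$. Set
$$\Lambda=200LD,\qquad \kappa=\lceil C\Lambda/\gamma\rceil,\qquad r=\Lambda h,$$
where $C$ is a large constant.

A *link* of a set $Z$ to a distribution $\pi$ is a family $\omega=(\omega_v)_{v\in Z}$, where $\omega_v$ is a unit flow from $v$ to $\pi$. Its *length* is $\max_vy(\omega_v)$. We write $A\cdot\omega=\sum_{v\in Z}A(v)\omega_v$.

The *network of $S$* has node set $S$ and two kinds of hyperedges:

- every hyperedge $e\subseteq S$, with capacity $\kappa c_e$ and length $y_e$;
- a *private copy* of every pair $a$ with both ends in $S$, with capacity $\Lambda U_a$ and length $y_a$.

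A feasible flow in this network is also a flow in the original hypergraph. Its load on $e$ is at most
$$\mathrm{cap}_S(e)=\kappa c_e\mathbf 1[e\subseteq S]+\Lambda\sum_{a\text{ of }e,\ a\subseteq S}U_a.$$
By (1), for any family of disjoint sets $S$,
$$\sum_S\mathrm{cap}_S(e)\le6\kappa c_e.\tag{2}$$

**Lemma 3.2** (Flow call). *Let $X,Y\subseteq S$ be disjoint, with poly-bounded supplies on $X$ and sink capacities on $Y$. In RNC we can compute a feasible flow $F$ in the network of $S$, given as weighted $X$–$Y$ paths of total value $|F|$, and $p:S\to[0,r]$ such that:*

1. *along each arc of each path, $p$ drops by at least the length of the arc;*
2. *$p=r$ at sources with unused supply, and $p=0$ at sinks with unused capacity;*
3. *if a network hyperedge has $\operatorname{osc}p$ greater than its length, then it is saturated, and each path through it drops there by exactly $\operatorname{osc}p$.*

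*In particular, every path has length at most $r$, and*
$$\sum_{e\subseteq S:\ \operatorname{osc}_ep>y_e}\kappa c_e\operatorname{osc}_ep\le r|F|.\tag{3}$$

*Proof.* Replace each network hyperedge $e$ by an arc $e_{\rm in}\to e_{\rm out}$ with the capacity of $e$ and with its length as cost. Add uncapacitated zero-cost arcs $v\to e_{\rm in}$ and $e_{\rm out}\to v$ for $v\in e$. Attach a super-source to $X$ and a super-sink to $Y$, with the given supplies and sink capacities. Join the super-source to the super-sink by an uncapacitated bypass of cost $r$.

Send more than the total supply at minimum cost, using Theorem 2.1 after scaling. Let $F$ be the flow outside the bypass. It is acyclic because lengths are positive.

Take optimal potentials $\tilde p$ with value $0$ at the super-sink. An unsaturated arc has potential drop at most its cost, and a used arc has drop at least its cost. The bypass is used, so the super-source has potential $r$. Hence all nodes on paths of $F$ have $\tilde p\in[0,r]$. Sources with unused supply have $\tilde p\ge r$, and sinks with unused capacity have $\tilde p\le0$. Let $p$ be $\tilde p$ clipped to $[0,r]$. Items 1 and 2 follow.

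For each $v\in e$ we have $\tilde p(e_{\rm out})\le\tilde p(v)\le\tilde p(e_{\rm in})$, with equality on the corresponding used arcs. Thus paths enter $e$ at a maximum of $p$ and leave at a minimum. If $\operatorname{osc}_ep$ exceeds the length, the middle arc is saturated. This proves item 3. Summing the drops along all paths gives (3). ∎

### 3.2 Random Cuts Preserve Links

Cutting $S$ creates new boundary mass. The next lemma links this mass at almost no cost.

**Lemma 3.3.** *Let $(F,p)$ be a flow call with supplies at most $A$ and sink capacities at most $4A$. We can sample $\theta\in(0,r)$ so that the sides $S^-=\{p<\theta\}$ and $S^+=\{p\ge\theta\}$ satisfy the following. Here $A'(v)$ is the mass of $v$ in its side, at the same scale.*

1. *$|A'|\le(1+4/\Lambda)|A|$.*
2. *Each $e\subseteq S$ is split with probability at most $2\operatorname{osc}_e(p)/r$.*
3. *Let $Y\subseteq Z\subseteq S$, and let $\omega$ be a link of $Z$ of length $\lambda$, both fixed before $\theta$ is sampled. We can compute a link $\omega'$ of $Z$ to the same distribution, of length at most $\lambda+r$, with*
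$$\mathbb E[A'\cdot\omega']\preceq(1+10/\Lambda)\,A\cdot\omega+F.$$

*Proof.* Call a pair $a\subseteq S$ *heavy* if $\operatorname{osc}_ap>y_a$, and *light* otherwise. The private copy of a heavy pair carries $\Lambda U_a$ units. Each path crosses a threshold at most once. So for every $\theta$, the heavy cut pairs have total $U$-weight at most $|F|/\Lambda\le|A|/\Lambda$.

For uniform $\theta$, the light cut pairs have expected $U$-weight at most $\sum_{a\subseteq S}U_ay_a/r\le|A|/(2\Lambda)$. We sample $\theta$ uniformly conditioned on this weight being at most $|A|/\Lambda$. The condition has probability at least $1/2$, which gives item 2. Each cut pair adds $U_a$ to the mass of both ends, which gives item 1.

For item 3, let $a$ be heavy and let $v$ be an end of $a$. Choose a path through the private copy of $a$ with probability proportional to its value. Follow it from $v$ to its sink $w$, and continue with $\omega_w$. In expectation this is a unit flow $\rho_{a,v}$ of length at most $\lambda+r$. For $v\in Z$, define $\omega'_v$ by
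$$A'(v)\,\omega'_v=A(v)\,\omega_v+\sum_{\text{light cut }a\ni v}U_a\,\omega_v+\sum_{\text{heavy cut }a\ni v}U_a\,\rho_{a,v}.$$

A light pair is cut with probability at most $2y_a/r$. So the middle sum has expectation at most $(2/\Lambda)A(v)\omega_v$.

Now add the last sums over all $v$. Each path of $F$ contributes at most two suffixes, each with $1/\Lambda$ times its value. A sink $w$ receives at most $4A(w)$ units of $F$. The total is therefore at most $(2/\Lambda)(F+4A\cdot\omega)$. Adding the three bounds proves item 3. ∎

### 3.3 Finding a Hub or a Balanced Cut

**Lemma 3.4.** *For some $T=O(\log^3n)$, at most $T$ successive flow calls in the network of $S$ produce one of the following outcomes.*

- *(Balanced.) A flow call $(F,p)$, with supplies and sink capacities at most $A$, for which $\{p=0\}$ and $\{p=r\}$ each have mass at least $|A|/16$.*
- *(Hub.) A set $R\subseteq S$ with $A(R)\ge|A|/2$, and a link $\psi$ of $R$ to $\pi=A|_R/A(R)$. The link has length at most $4Tr$, and $A\cdot\psi\preceq4T\,\mathrm{cap}_S$.*

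*Proof.* For each $v\in S$, we maintain a distribution $\varphi_v$ over walks starting at $v$. Let $q_v$ be the distribution of its endpoint. Initially the walk is empty. We store $\varphi_v$ as one flow for each endpoint. The distance between nodes $u$ and $v$ is taken to be $\|q_u-q_v\|_1$.

*One round.* Stop if some ball of radius $1/2$ has mass at least $|A|/2$. Otherwise apply Theorem 2.2 with $\xi=\Theta(1/\log n)$, chosen so that a $\xi$-ball is split with probability at most $1/16$. Repeat until the nodes whose balls are split have mass at most $|A|/8$. Each trial succeeds with probability at least $1/2$.

Every part has mass below $|A|/2$. So the parts can be put into two groups, each of mass at least $|A|/4$. Discard the nodes whose balls are split. This leaves sets $X,Y$, each of mass at least $|A|/8$, at distance at least $\xi$.

Make a flow call from $X$ to $Y$, with supplies and sink capacities $A$. If $|F|<|A|/16$, Lemma 3.2(2) gives the balanced outcome.

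Otherwise update all walks simultaneously. For each path $P$ of $F$ between $v$ and $w$, with probability $F(P)/(2A(v))$ the new walk of $v$ follows $P$ and then the old walk of $w$. Do the same for $w$ with $P$ reversed. With the remaining probability, a node keeps its old walk.

The weight of each old $\varphi_v$ in $A\cdot\varphi$ is unchanged. Hence the loads of $A\cdot\varphi$ increase by those of $F$, and $\max_v y(\varphi_v)$ increases by at most $r$.

*Number of rounds.* The new $q_v$ is a mixture of the old $q_v$ and the midpoints $(q_v+q_w)/2$, with weight $F(P)/A(v)$ on the midpoint for $P$. By concavity and Pinsker's inequality, $\sum_vA(v)\mathrm{Ent}(q_v)$ increases by at least
$$\sum_PF(P)\Big(2\,\mathrm{Ent}\big(\tfrac{q_v+q_w}2\big)-\mathrm{Ent}(q_v)-\mathrm{Ent}(q_w)\Big)\ge\frac{|F|\xi^2}4\ge\frac{|A|\xi^2}{64}.$$
This potential never exceeds $|A|\ln n$, so there are $O(\log^3n)$ rounds.

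*The hub.* Let $R$ be the ball at which we stop. For $u,v\in R$, the pointwise minimum of $q_u$ and $q_v$ has total weight at least $1/2$. Sample $w$ proportionally to this minimum. Follow $\varphi_u$ conditioned on ending at $w$, and then the reverse of $\varphi_v$ conditioned on ending at $w$. This gives a unit flow from $u$ to $v$ with loads at most those of $2(\varphi_u+\varphi_v)$.

Let $\psi_u$ be the average of these flows over $v\sim\pi$. Its length is at most $4Tr$, and $A\cdot\psi\preceq4A\cdot\varphi\preceq4T\,\mathrm{cap}_S$. ∎

### 3.4 The Construction

We build a tree of *clusters* with root $V$. At each scale, the clusters partition $V$ and refine those of the previous, larger scale. Each cluster $K$ has a *hub* $\pi_K$, which is a distribution that need not be supported in $K$. Each non-root cluster also has a unit flow $\chi_K$ from its hub to the hub of its parent.

The root's hub is an arbitrary node. Link $V$ to it by paths with the fewest arcs, and call $\mathrm{Split}(V,H,\omega)$ with this link $\omega$. In every call, $\omega$ links $S$ to the hub of the current parent cluster.

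**Algorithm** $\mathrm{Split}(S,h,\omega)$. Run Lemma 3.4.

*In the balanced outcome:*

1. Cut $S$ by Lemma 3.3, and extend $\omega$ to $\omega'$ using $Z=S$.
2. Call $\mathrm{Split}(S^-,h,\omega')$ and $\mathrm{Split}(S^+,h,\omega')$.

*In the hub outcome $(R,\pi,\psi)$:*

1. Make a flow call $(F,p)$ from $S\setminus R$, with supplies $A$, to $R$, with sink capacities $4A$.
2. Put $Z=R\cup\{p<r\}$. Each $v\in Z\setminus R$ sends its entire supply. Define $\psi_v$ by following these paths and then $\psi$.
3. Cut $S$ by Lemma 3.3. With the same threshold, extend the link $\psi$ of $Z$ to $\psi'$, and the link $\omega$ of $S$ to $\omega'$.
4. Make $K=S^-\subseteq Z$ a cluster of scale $h$. Set $\pi_K=\pi$ and $\chi_K=\sum_{v\in R}\pi(v)\omega_v$.
5. If $S^+\ne\emptyset$, call $\mathrm{Split}(S^+,h,\omega')$. If $h>h_0$, call $\mathrm{Split}(K,h/2,\psi')$ with $K$ as the parent.

The *depth* of a call is the number of its proper ancestors in the recursion that have the same scale. Calls of the same scale and depth have disjoint sets.

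**Lemma 3.5.** *For each scale $h$, the following hold.*

1. *Every call has depth less than $D$.*
2. *At each depth, the total mass of the calls is $O(1/h)$.*
3. *Every link $\omega$ passed to a call has length $O(T\Lambda h)$. At each depth, $\mathbb E\sum_{\rm calls}A\cdot\omega\preceq O(TD\kappa)\,c$.*

*Moreover, every cluster of scale $h_0$ is a single node and is its own hub.*

*Proof.* In the balanced outcome, each side has $A$-mass at most $15|A|/16$. In the hub outcome, $|F|\le|A|/2$, so the full sinks have mass at most $|A|/8$. All other nodes of $R$ have $p=0$ and lie in $S^-$. Thus $A(S^-)\geq 3|A|/8$.

By Lemma 3.3(1), every recursive call at the same scale has mass at most $(15/16+4/\Lambda)|A|\le31|A|/32$. This proves item 1.

Within one scale, total mass grows by a factor of at most $(1+4/\Lambda)^D\le3/2$. Passing from scale $2h$ to scale $h$ adds $O(1/h)$, by (1). The total mass $m_h$ of the clusters of scale $h$ therefore satisfies
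$$hm_h\le\tfrac34(2h\,m_{2h})+O(1).$$
The initial mass is at most $10/H$, and item 2 follows.

For item 3, first consider depth zero. At scale $H$, the initial link has length at most $H$ and load at most $10$. At a smaller scale $h$, the links are the $\psi'$ produced at scale $2h$.

After step 2, $\psi$ has length $O(T\Lambda h)$, and $A\cdot\psi\preceq(20T+1)\mathrm{cap}_S$. By Lemma 3.3(3), $\psi'$ obeys the same bounds up to a constant, in expectation for the load. Halving the scale at most doubles each mass. Summing over the $D$ depths of scale $2h$ and using (2) gives expected load $O(TD\kappa)c$. These bounds do not involve the links $\omega$ of scale $2h$, so nothing accumulates across scales.

Each further depth adds at most $r$ to the length. It multiplies the expected load by at most $1+10/\Lambda$ and adds at most $6\kappa c$. Since $D=O(T)$ and $(1+10/\Lambda)^D\le2$, item 3 follows.

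At scale $h_0$ we have $r<\min_ey_e$, so every flow call returns the zero flow. Each $q_v$ stays a point mass, so $R$ is a single node. All other nodes get $p=r$ in step 1, and hence $K=R$. ∎

### 3.5 Proof of Theorem 3.1

Write $h(K)$ for the scale of a non-root cluster $K$. For one tree, define
$$f_j=\sum_Kd_j(K)\,\chi_K,\qquad x_j(v)=\sum_{K\ni v}h(K)\operatorname{sign}d_j(K),$$
where a negative multiple of a flow means the corresponding multiple of its reverse.

**Routing.** The divergence of $f_j$ is $\sum_Kd_j(K)(\pi_K-\pi_{\mathrm{parent}(K)})$. The hubs of internal clusters cancel, and $d_j(V)=0$. The leaves are single nodes, so the sum equals $d_j$.

**Length.** By Lemma 3.5(3), $y(\chi_K)=O(T\Lambda h(K))$. Therefore
$$y(f)\le O(T\Lambda)\sum_Kh(K)\|d(K)\|=O(T\Lambda)\langle x,d\rangle .$$
This gives $\alpha=O(T\Lambda)=O(\log^5n)$.

**Congestion.** Suppose that $K$ is created by the call $(S,h,\omega)$. By (1) and Lemma 3.3(1), $\|d(K)\|\le U(\partial K)\le2|A|$. Since $A(R)\ge|A|/2$, we have $\chi_K\preceq(2/|A|)\,A\cdot\omega$. So $K$ contributes at most $4A\cdot\omega$ to the load. Summing over scales and depths,
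$$\mathbb E f[e]\le O(LD^2T\kappa)\,c_e=O(\gamma^{-1}\log^8n)\,c_e.$$

**Stretch.** Let $h_e$ be the scale of the call that first splits $e$. At larger scales $e$ lies in one cluster, so $\operatorname{osc}_ex_j\le4h_e$ for every $j$. Let $p$ denote the potential used for the cut of each call. By Lemma 3.3(2),
$$\mathbb E[4h_e]\le\frac8\Lambda\ \mathbb E\sum_{\text{calls with }e\subseteq S}\operatorname{osc}_ep .$$

At most $LD$ calls contain $e$. So the terms with $\operatorname{osc}_ep\le y_e$ contribute at most $y_e$. Let $\zeta_e$ be the contribution of the other terms. By (3) and Lemma 3.5(2),
$$\sum_ec_e\zeta_e\le\frac8\kappa\ \mathbb E\sum_{\rm calls}h|A|=O(LD/\kappa)\le\gamma/2.$$

**Averaging.** Build polynomially many independent trees in parallel, and average their flows and potentials. The routing and length statements are linear, so they hold for the averages.

The variables $h_e$ and $f[e]$ are always at most $\mathrm{poly}(n)$. For $f[e]$ this follows from the length bound. By Hoeffding's inequality, with high probability all sample means of $4h_e$ and $f[e]$ are within $\gamma/(2\sum_ec_e)$ of their expectations. Let $z_e$ be the positive part of the sample mean of $4h_e$ minus $y_e$. Items 1–4 follow.

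A tree takes $O(LDT)$ rounds of flow calls and has polynomially many calls in total. The remaining steps are sorting, sampling and linear combinations of polynomial-size arrays. ∎

## 4 The Approximation Scheme

We now prove Theorem 1.1. We first obtain almost optimal length at polylogarithmic congestion. We then reduce the congestion, and finally merge commodities.

### 4.1 Almost Optimal Length

**Lemma 4.1.** *Let $y$ be positive and poly-bounded. Suppose that some flow $f^*$ routes $b$ with congestion at most $1$ and $y(f^*)\le1$. Suppose we are given a flow $f^0$ routing $b$ with congestion at most $3$ and $y(f^0)\le3$. With $\mathrm{poly}(\log n,1/\epsilon)$ successive uses of Theorem 3.1, we can route $b$ with length at most $1+\epsilon$ and congestion at most $W=O(\epsilon^{-1}\log^{13}n)$.*

*Proof.* Consider all multi-commodity flows $g$ with congestion at most $1$ and $y(g)\le1$, with no constraint on their divergence. Represent $g$ by the coordinates $y_ag_j(a)$ and one slack coordinate $1-y(g)$. These vectors form a convex subset $\mathcal W$ of a simplex, and it contains the vector $w^*$ of $f^*$.

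Run Theorem 2.3 on $\mathcal W$ for $\tau$ rounds. Let $g^t$ be the flow represented by $w^t$. The residual demand $d^t=b-\operatorname{div}g^t$ is routed by $f^0$ plus the reverse of $g^t$. This flow has congestion and length at most $4$. Apply Theorem 3.1 to it with $\gamma=\epsilon/(4\alpha)$, obtaining $(f^t,x^t,z^t)$.

For an arc $a=(e,u,v)$, let the gain $G^t(j,a)$ be $(x_j^t(u)-x_j^t(v))/y_e$ clipped to $[-1,1]$. The slack coordinate has gain zero. By Theorem 3.1(1),
$$|x_j^t(u)-x_j^t(v)-y_eG^t(j,a)|\le z^t_e.$$
Both $f^*$ and $g^t$ have congestion at most $1$. Hence Theorem 3.1(2) gives
$$\langle x^t,d^t\rangle=\sum_{j,\ a=(e,u,v)}\big(f_j^*(a)-g_j^t(a)\big)\big(x_j^t(u)-x_j^t(v)\big)\le\langle G^t,w^*-w^t\rangle+2\gamma.$$

For a suitable $\tau=O(\alpha^2\epsilon^{-2}\log n)$, Theorem 2.3 shows that some round has $\langle x^t,d^t\rangle\le\epsilon/\alpha$. In that round $y(f^t)\le\epsilon$, and $g^t+f^t$ is the required flow.

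It remains to compute $w^t$. Put $E_i=\exp(\eta\sum_{s<t}G_i^s)$, and let $E_e$ be the sum of $E_i$ over the coordinates belonging to $e$. By the optimality conditions, such a coordinate equals $E_i\min(\mu,\,y_ec_e/E_e)$, and the slack coordinate equals $\mu$. The value $\mu$ that makes the total $1$ is found by sorting the breakpoints. ∎

### 4.2 Almost Optimal Congestion

For a flow $f$, define one ratio $\rho_e(f)=f[e]/c_e$ for each hyperedge, and a budget ratio $\rho_0(f)=\ell(f)/B$.

**Lemma 4.2.** *Suppose that some routing of $b$ has all ratios at most $1$, and we are given one with all ratios at most $3$. With $\mathrm{poly}(\log n,1/\epsilon)$ successive uses of Lemma 4.1, we can compute a routing with all ratios at most $1+O(\epsilon)$.*

*Proof.* We use multiplicative weights [PST95]. Keep a weight for each of the $|E|+1$ ratios, initially $1$. In each round, normalize the weights to a distribution $\sigma$, and set
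$$y_e=\frac1{1+2\epsilon}\Big(\frac{\sigma_e}{c_e}+\frac{(\sigma_0+\epsilon)\ell_e}B\Big).$$
Round $y_e$ up to a positive multiple of $1/M$, where $M$ is a fixed polynomial with $\sum_ec_e/M\le\epsilon/2$.

A flow with all ratios at most $s$ has $y$-length at most $s$, so Lemma 4.1 applies. Its output $f$ satisfies
$$\sum_i\sigma_i\rho_i(f)+\epsilon\rho_0(f)\le(1+2\epsilon)(1+\epsilon)\le1+4\epsilon.$$
In particular $\rho_0(f)\le3/\epsilon$, so we may take $W$ to bound every ratio. Multiply weight $i$ by $1+\epsilon\rho_i(f)/W$.

The total weight grows by a factor of at most $\exp(\epsilon(1+4\epsilon)/W)$ per round. Weight $i$ grows by a factor of at least $(1+\epsilon)^{\rho_i(f)/W}$. After $\lceil W\epsilon^{-2}\ln(|E|+1)\rceil$ rounds, the average flow $\bar f$ therefore has
$$\rho_i(\bar f)\le\frac{\epsilon}{\ln(1+\epsilon)}(1+5\epsilon)=1+O(\epsilon)$$
for every $i$. ∎

### 4.3 Proof of Theorem 1.1

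Every subset of the commodities can be routed with all ratios at most $1$, by restricting a feasible flow for all of them. Arrange the commodities as the leaves of a balanced binary tree.

At each leaf, compute an exact minimum-cost flow by Theorem 2.1, representing hyperedges as in Lemma 3.2. At an internal node, suppose that both children have routings with ratios at most $1+\epsilon$. Their union has ratios at most $3$. Lemma 4.2, with its accuracy rescaled by a constant, brings the ratios back to $1+\epsilon$.

The tree has $O(\log n)$ levels, and the nodes of each level are processed in parallel. In total there are $\mathrm{poly}(\log n,1/\epsilon)$ rounds of polynomially many flow calls. A union bound gives success with high probability.

*Precision.* The only irrational numbers are the iterates $g^t$ in Lemma 4.1. We approximate them from below by multiples of $1/\mathrm{poly}(n)$. They stay in $\mathcal W$, and the regret changes by $1/\mathrm{poly}(n)$. Each use of Theorem 3.1 then depends only on the poly-bounded data $y,U,d$. It can be run in exact rational arithmetic, since all its denominators divide a product of polynomially many integers of polynomial length. Thus bit lengths do not accumulate between rounds. ∎

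## 5 Hardness for Symmetric Demands

Theorem 1.2 follows from the reduction below. Notation in this section is independent of Sections 3 and 4.

**Theorem 5.1.** *Given a Boolean circuit of size $n$ with its input, and an integer $2\le K\le n$, we can construct an edge-capacitated directed graph and a symmetric demand, of size at most $N=2^{O(K^3\log^2n)}$, with the following property. The minimum congestion is at most $1$ if the circuit outputs $1$, and at least $K/2$ otherwise. The construction takes $\mathrm{poly}(N)$ work and $\mathrm{poly}(\log N)$ depth.*

*Proof of Theorem 1.2.* Take $K=\lceil\log n\rceil^3$. Then $\log N=O(\log^{11}n)$, so $(\log N)^{1/4}=o(K)$. The assumed algorithm distinguishes the two cases. This gives a shallow algorithm for circuit evaluation, which is P-complete. ∎

### 5.1 A Network of Transcripts

We may assume that the circuit has layers $0,\dots,T$, each indexed by $\{0,1\}^m$, where $T=\mathrm{poly}(n)$ and $2\le m=O(\log n)$. Layer $0$ holds constants. Every other gate is a NAND of two gates of the preceding layer, and all gates of layer $T$ compute the output.

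Put $R=T(2m+1)$. Let $\mathbb F$ be a prime field of size $q$ with $KRm\le q\le2KRm$. A *message* is a univariate polynomial over $\mathbb F$ of degree at most $m$.

The next lemma is the protocol of [GKR15] in the form we need.

**Lemma 5.2.** *There are functions $P_0,\dots,P_R:\mathbb F^{3m}\to\mathbb F$ and maps $\mathrm{next}_i(w,r)$ and $\mathrm{check}_{i,w}$ with the following properties. The function $P_0$ is constantly the output bit. For each $i<R$:*

1. *for each $r\in\mathbb F$, the map $w\mapsto\mathrm{next}_i(w,r)$ permutes $\mathbb F^{3m}$;*
2. *for each $w$, the function $M_{i,w}(r)=P_{i+1}(\mathrm{next}_i(w,r))$ is a message, and $\mathrm{check}_{i,w}(M_{i,w})=P_i(w)$.*

*The maps and $P_R$ can be evaluated in NC from the description of the circuit and its input.*

*Proof.* Let $V_t$ be the multilinear extension of the values in layer $t$. Let $W_t(z,u,v)$ be the multilinear extension of the indicator that gate $z$ of layer $t$ has inputs $u,v$. Then
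$$V_t(z)=\sum_{u,v\in\{0,1\}^m}W_t(z,u,v)\big(1-V_{t-1}(u)V_{t-1}(v)\big).$$

Write $w=(z,u,v)$. For $0\le j\le2m$, let $S_{t,j}(w)$ be this sum with the first $j$ coordinates of $(u,v)$ fixed as in $w$, and the others summed over $\{0,1\}$. Thus $S_{t,0}(w)=V_t(z)$. The functions $P_i$ are, in order,
$$S_{T,0},\dots,S_{T,2m},\ S_{T-1,0},\dots,S_{1,2m},\ V_0(z).$$

From $S_{t,j}$ with $j<2m$, the map $\mathrm{next}$ adds $r$ to coordinate $j+1$ of $(u,v)$. The true message has degree at most $2$. If that coordinate of $w$ is $\beta$, the check of a message $M$ is $M(-\beta)+M(1-\beta)$.

From $S_{t,2m}$, put $\mathrm{next}(w,r)=(u+r(v-u),\,v-u,\,z)$. The true message is $V_{t-1}(u+r(v-u))$, which has degree at most $m$. The check is $W_t(w)(1-M(0)M(1))$. ∎

We define a directed acyclic graph $\Gamma$ with source $s$, sink $t$, and *states* $(i,w,a)$ for $0\le i\le R$, $w\in\mathbb F^{3m}$ and $a\in\mathbb F$. Join $s$ to every state $(0,w,1)$, and join every state $(R,w,P_R(w))$ to $t$.

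For each state $(i,w,a)$ with $i<R$, each message $M$ with $\mathrm{check}_{i,w}(M)=a$, and each $r\in\mathbb F$, add a new path from that state to $(i+1,\mathrm{next}_i(w,r),M(r))$. The path has one internal vertex for each message $M'$, in a fixed order. That vertex gets the *label* $(i,w,M')$ if $M'\ne M$ and $M'(r)=M(r)$. Otherwise it is unlabeled.

The graph $\Gamma$ is layered, with $s$ in layer $0$ and $t$ in some layer $\Delta$. Vertices with the same label lie in the same layer. Its size is $N_0=2^{O(\log^2n)}$. Put $Q=q^{3m+1}$.

**Lemma 5.3.** *If the output is $1$, then $\Gamma$ has an $s$–$t$ flow of value $Q$ whose total load on the vertices of any one label is at most $m$. If the output is $0$, there is a set $\mathcal C$ of labels with $m|\mathcal C|\le Q/K$ such that every $s$–$t$ path contains a vertex with a label in $\mathcal C$.*

*Proof.* Call a state *true* if $a=P_i(w)$.

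If the output is $1$, send $q$ units through every true state. From $(i,w,P_i(w))$, send one unit along the path for $(M_{i,w},r)$, for each $r$. Flow is conserved by Lemma 5.2. A label $(i,w,M')$ is used only if $M'\ne M_{i,w}$, and then once for each root of $M'-M_{i,w}$. There are at most $m$ roots.

If the output is $0$, let $\mathcal C$ consist of all labels $(i,w,M_{i,w})$. Then $m|\mathcal C|=mRQ/q\le Q/K$. The first state of an $s$–$t$ path is false and its last state is true. Consider a step from a false state $(i,w,a)$ to a true state, using $(M,r)$. Since $\mathrm{check}_{i,w}(M)=a\ne P_i(w)$, we have $M\ne M_{i,w}$. Since the next state is true, $M(r)=M_{i,w}(r)$. So this step contains the label $(i,w,M_{i,w})$. ∎

### 5.2 Turning Labels into Capacities

Identifying all vertices with the same label would create new paths. We prevent useful new paths with two lifts.

**The First Lift: Large Girth.** Number the labeled vertices $v_1,v_2,\dots$. We need a group $\mathcal G$ of size $N_0^{O(K)}$, with elements $\sigma_i$ such that no nonempty reduced word of length at most $2K$ in them is the identity.

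We use the construction of Margulis [Mar82]. The matrices $X=\begin{pmatrix}1&2\\0&1\end{pmatrix}$ and $Y=\begin{pmatrix}1&0\\2&1\end{pmatrix}$ generate a free group, so the $\sigma_i=X^iYX^{-i}$ are free generators of a subgroup. Words of length at most $2K$ in them have entries bounded by $N_0^{O(K)}$. Take $\mathcal G$ to be $\mathrm{SL}_2$ modulo an integer larger than twice this bound.

For every *type* $\tau\in\mathcal G$, take a copy $\Gamma_\tau$ of $\Gamma$ and add a *return arc* $t_\tau\to s_\tau$. All these arcs have type $\tau$. Identify the copy of $v_i$ in $\Gamma_\tau$ with the *shared vertex* $(\mathrm{label}(v_i),\tau\sigma_i)$. Call the resulting graph $H$.

Consider the bipartite incidence graph between types and shared vertices, with one edge for each $(\tau,i)$. A cycle through $j$ types gives a relation $\sigma_{i_1}\sigma_{i_2}^{-1}\cdots\sigma_{i_{2j-1}}\sigma_{i_{2j}}^{-1}=1$. Consecutive indices differ because consecutive edges differ. Therefore:

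$(\ast)$ *Any $K$ types, together with all shared vertices, induce a forest in the incidence graph.*

**The Second Lift: Convex Position.** Number the types $1,\dots,|\mathcal G|$, and put $\nu(\tau)=(1,\tau,\tau^2,\dots,\tau^{2K})$. Let $Z=(\mathbb Z/P)^{2K+1}$, where $P=2K\Delta|\mathcal G|^{2K}$.

The graph $G$ has vertex set $V(H)\times Z$. For every $\xi\in Z$:

- an arc $u\to v$ of $\Gamma_\tau$ gives the arc $(u,\xi)\to(v,\xi+\nu(\tau))$;
- the return arc of type $\tau$ gives the arc $(t_\tau,\xi)\to(s_\tau,\xi-\Delta\nu(\tau))$.

These arcs have capacity $Q$. Each lift of a shared vertex has capacity $m$, implemented by splitting it into an arc.

For each $(\tau,\xi)$, there is demand $Q$ in both directions between $(s_\tau,\xi)$ and $(t_\tau,\xi+\Delta\nu(\tau))$. There are $I=|\mathcal G||Z|$ such pairs. The instance has size $N_0^{O(K^3)}$, and its arcs can be listed independently in parallel within the stated bounds.

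**Lemma 5.4.** *Suppose the output is $0$. Every closed walk in $G$ through both ends of a demand pair either uses more than $K$ return arcs, or visits a lifted shared vertex whose label is in $\mathcal C$.*

*Proof.* Let the walk belong to a pair of type $\tau$. Suppose that it uses $j\le K$ return arcs, counted with multiplicity, of types $\theta_1,\dots,\theta_j$. By the layering, it uses exactly $j\Delta$ other arcs. Since it is closed,
$$\sum_{\text{non-return arcs }a}\nu(\mathrm{type}(a))=\Delta\sum_{l=1}^j\nu(\theta_l)$$
modulo $P$. All coordinates on both sides lie in $[0,P)$, so the equality holds over the integers.

The polynomial $\prod_l(\theta-\theta_l)^2$ is a linear function of $\nu(\theta)$. It is nonnegative and vanishes exactly at the $\theta_l$. Applying it to the equality shows that every arc of the walk has a type among $\theta_1,\dots,\theta_j$. These include $\tau$, since the walk leaves a lift of $s_\tau$.

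Project to $H$ the part of the walk from $s_\tau$ to $t_\tau$. Consider a maximal subwalk whose arcs have types other than $\tau$. It starts and ends at shared vertices of $\Gamma_\tau$. These two vertices coincide, since otherwise the incidence graph would contain a cycle contradicting $(\ast)$.

Delete all such subwalks. What remains, up to the first visit to $t_\tau$, is an $s_\tau$–$t_\tau$ path in $\Gamma_\tau$. By Lemma 5.3, it contains a label in $\mathcal C$. ∎

### 5.3 Proof of Theorem 5.1

**Output 1.** Route each forward demand by the lift of the flow from Lemma 5.3 in its own copy $\Gamma_\tau$. Route each backward demand on its own return arc. Every lifted arc is used by only one pair, so it has load at most $Q$.

Fix a lifted shared vertex with label $\lambda$. For each $v_i$ with that label, exactly one pair $(\tau,\xi)$ maps $v_i$ to it. Its load is therefore the total load on $\lambda$ in $\Gamma$, which is at most $m$. The congestion is at most $1$.

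**Output 0.** Take any routing with congestion $\rho$. For each pair, combine its forward and backward paths into closed walks. These walks have total value $IQ$.

The return arcs have total capacity $IQ$. So the walks with more than $K$ return arcs have total value at most $\rho IQ/K$.

The lifted shared vertices with labels in $\mathcal C$ have total capacity at most $Im|\mathcal C|\le IQ/K$. So the walks visiting them also have total value at most $\rho IQ/K$.

By Lemma 5.4, every walk is of one of these two kinds. Hence $IQ\le2\rho IQ/K$, and $\rho\ge K/2$. ∎
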